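\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Volume of multi-partitioned manifolds and Schoen's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed hyperbolic manifold of dimension $n$. Schoen conjectured that a metric on $M$ with scalar curvature at least $-n(n-1)$ has at least the volume of the hyperbolic metric.

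We prove this conjecture for $n\le 7$, together with its version for maps of non-zero degree. In dimension $3$ this gives a proof without Ricci flow.

As an application, the Yamabe invariant of a closed hyperbolic manifold of dimension $3\le n\le 7$ is attained by the hyperbolic metric, and only hyperbolic metrics give equality in the volume bound.

The proof has two parts. The first is a sharp lower bound for a weighted volume of a manifold partitioned by $n$ hypersurfaces. The second concerns metrics which almost minimize this weighted volume. Although their curvature is not controlled, they satisfy the gradient estimates of an Einstein metric outside a set of small measure. The first part shows that this exceptional set cannot carry any of the degree.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed hyperbolic manifold $M$ of dimension $n$. Its universal covering is partitioned by $n$ hyperplanes which meet in one point. This large scale feature rules out positive scalar curvature on $M$, for instance by the multi-partitioned index theorem of Schick and Zadeh \cite{SZ}. An index does not say, however, how much negative scalar curvature a metric must have. Schoen \cite{Schoen} conjectured the precise answer: among the metrics on $M$ with $\scal\ge -n(n-1)$, the hyperbolic one has the least volume.

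We prove this up to dimension seven.

\begin{theorem}\label{theo:main}
Let $3\le n\le 7$. Let $M$ be a closed connected oriented Riemannian $n$-manifold with sectional curvature $\le -1$ and residually finite fundamental group, for example a hyperbolic one. Let $(N,g)$ be a closed oriented Riemannian $n$-manifold and $F\colon N\to M$ a continuous map. Then
\begin{equation}\label{eq:main}
\int_N \exp\Big(-\frac{\scal_g+n(n-1)}{2(n-1)}\Big)\,d\vol_g\ \ge\ |\deg F|\,\vol(M).
\end{equation}
In particular, if $\scal_g\ge -n(n-1)$ then $\vol(N,g)\ge|\deg F|\vol(M)$.
\end{theorem}

\begin{remark}
No spin structure is needed. The bound $n\le7$ is used once, for the regularity of minimizing hypersurfaces. We do not prove the conjecture for $n\ge 8$; see Section \ref{sec:open}.
\end{remark}

For surfaces, Schoen's inequality follows from the Gauss--Bonnet theorem. For $n=3$ it follows from Perelman's Ricci flow with surgery \cite{Per1,Per2}, compare \cite{AST}. In all dimensions, Besson, Courtois and Gallot proved it near the hyperbolic metric \cite{BCG91}, and under the stronger hypothesis $\Ric\ge-(n-1)$ \cite{BCG95,BCG99}. The latter proof goes through the volume entropy. Kazaras, Song and Xu \cite{KSX} showed that the entropy bound it needs can fail if one only assumes $\scal\ge-n(n-1)$. LeBrun \cite{LeBrun} obtained the analogue for complex hyperbolic surfaces by Seiberg--Witten theory. Finally, the recent preprint \cite{OpenAI} establishes Gromov's integral scalar curvature bound for the simplicial volume. This gives Schoen's inequality up to a factor depending on $n$. We do not use that result.

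Our proof is variational. A metric of least volume would be Einstein, so that \cite{BCG95} would apply to it. There is no a priori reason for such a metric to exist, and we work with minimizing sequences of the following functional. Throughout, we put
\[
\sigma:=\frac1{2(n-1)},\qquad \cL_g:=-4\Delta_g+\scal_g,
\]
and we fix $M$ as in Theorem \ref{theo:main} and a number $\kappa>0$.

\begin{definition}\label{def:Z}
A \emph{triple} $(N,g,F)$ consists of a closed oriented Riemannian $n$-manifold, possibly disconnected, and a smooth map $F\colon N\to M$ of non-zero degree. A positive continuous function $w$ on $N$ is \emph{admissible} if
\[
\sigma\cL_g-\kappa|dF|^2+\log w\ge0
\]
as a quadratic form, where $|dF|$ is the Hilbert--Schmidt norm. The \emph{weighted volume} $Z(g,F)$ is the infimum of $\int_N w\,d\vol_g$ over admissible $w$. For $A\in[1,\infty]$, let $V_A$ be the infimum of $Z(g,F)/|\deg F|$ over all triples for which $F$ is $A$-Lipschitz.
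\end{definition}

Up to a constant, $-\log Z$ is the expander entropy of Feldman, Ilmanen and Ni \cite{FIN}, coupled to a map as in \cite{Muller}. We will show that $V_\infty\ge e^{n/2}\vol(M)$ for every $\kappa>0$. The metrics in a minimizing sequence may degenerate badly, and the following result is our substitute for compactness.

\begin{proposition}\label{prop:lip}
We have $V_\infty>0$. There are triples $(N_i,g_i,F_i)$ with $Z(g_i,F_i)/|\deg F_i|\to V_\infty$ such that $F_i$ is homotopic to a smooth map $G_i$ whose Lipschitz constant is bounded independently of $i$.
\end{proposition}

We extract information from almost minimality by stretching the metric along the gradient of a function. Deformations of this kind go back to the use of Jang's equation by Schoen and Yau \cite{SY81}. Here they replace the Bochner formula and yield, outside a set of small measure, the sharp form of Yau's gradient estimate \cite{Yau}. This estimate is fed into the barycenter method of \cite{BCG95}. The exceptional set is handled by Theorem \ref{theo:part}, a volume estimate for multi-partitioned manifolds. Its proof refines the Schoen--Yau descent \cite{SY79} with Gromov's $\mu$-bubbles \cite{Gromov}.

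Theorem \ref{theo:main} has the following consequence.

\begin{theorem}\label{theo:yamabe}
Let $M$ be a closed hyperbolic manifold of dimension $3\le n\le7$. Its Yamabe invariant is $-n(n-1)\vol(M)^{2/n}$. A metric on $M$ with $\scal\ge-n(n-1)$ and with the same volume as the hyperbolic metric is hyperbolic.
\end{theorem}

\section{Basics of weighted scalar curvature}\label{sec:basics}

Let $m=e^{-f}\vol_g$ be a smooth positive measure on a closed Riemannian manifold. We write $\dv_mX=\dv X-X\cdot\nabla f$. Following Perelman \cite{Per1}, the weighted scalar curvature is
\[
S(g,m):=\scal_g+2\Delta f-|\nabla f|^2 .
\]
For $v=\phi e^{-f/2}$, integration by parts gives
\begin{equation}\label{eq:ground}
\int v\,\cL_gv\,d\vol_g=\int\big(4|\nabla\phi|^2+S(g,m)\phi^2\big)\,dm .
\end{equation}
In particular $\cL_g\ge S(g,m)$ for every $m$.

\begin{lemma}\label{lem:canonical}
For each triple there is a unique smooth $f$ such that $m=e^{-f}\vol_g$ satisfies
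\begin{equation}\label{eq:canonical}
\sigma S(g,m)-\kappa|dF|^2=f .
\end{equation}
We have $Z(g,F)=m(N)$, and each admissible $w$ satisfies
\begin{equation}\label{eq:hellinger}
\int\big(\sqrt w-e^{-f/2}\big)^2d\vol_g\le\int w\,d\vol_g-m(N).
\end{equation}
\end{lemma}
\begin{proof}
For $v=e^{-f/2}$ the equation reads $\sigma\cL_gv-\kappa|dF|^2v+2v\log v=0$. Small positive constants are subsolutions and large ones are supersolutions, so a positive solution exists. By \eqref{eq:ground}, $e^{-f}$ is admissible. Testing the admissibility of $w$ with $v$ gives
\[
0\le\int v^2\log(w/v^2)\le2\int(v\sqrt w-v^2),
\]
which is \eqref{eq:hellinger}. Hence $e^{-f}$ is the unique minimizer in Definition \ref{def:Z}.
\end{proof}

We call $m$ the \emph{canonical measure} of the triple and put $\mu:=m/Z(g,F)$.

Next we describe the deformations. For a smooth function $u$ put $t=|\nabla u|$. Where $t>0$, put $\nu=\nabla u/t$, let $\II$ be the second fundamental form of the level sets, and denote the derivative along $\nu$ by a dot.

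\begin{definition}
A \emph{profile} is a function $\omega\colon[0,\infty)\to[0,1)$ such that $\omega(t)/t$ is a smooth function of $t^2$ and $W:=(1-\omega^2)^{-1/2}$ satisfies $0\le tW'/W\le2$. Put $Y=\omega(t)\nu$. The \emph{stretched metric} $g'$ is defined by $(g')^{-1}=g^{-1}-Y\otimes Y$.
\end{definition}

Thus $g'\ge g$, $\vol_{g'}=W\vol_g$ and $|\nabla u|_{g'}=t/W$.

\begin{lemma}\label{lem:stretch}
Let $m$ be the canonical measure of $(N,g,F)$ and $D=\dv_mY$. Define $\Gamma$ in one of the following two ways.
\begin{enumerate}
\item $\Gamma=D^2+2Y\cdot\nabla D$.
\item If $\omega$ vanishes near $0$ and $\Theta$ is a smooth function supported in $\{t>0\}$,
\[
\Gamma=\omega^2|\II|^2+W^2\dot\omega^2-D^2+\dv_m(\Theta\nu)-\tfrac14W^2(2\omega D-\Theta)^2 .
\]
\end{enumerate}
Then $(N,g',F)$ has an admissible function $w$ with $w\vol_{g'}=Jm$, where
\[
J=W\exp\big(-\sigma\Gamma-\kappa|dF(Y)|^2\big).
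\]
\end{lemma}
\begin{proof}
Where $t>0$, write locally $g=t^{-2}du^2+g_u$ and $m=e^{-k}\,du\,\vol_{g_u}$, with $g_u$ the metrics of the level sets $\Sigma$. The Gauss and Riccati equations give
\[
\scal_g=\scal_\Sigma-2t\Delta_\Sigma(1/t)-2\nu(\tr\II)-(\tr\II)^2-|\II|^2 .
\]
For a vector field $X$ put $Q(X)=(\dv_mX)^2+2X(\dv_mX)$. This depends on $m$ but not on the metric. Adding $2\Delta f-|\nabla f|^2$ and using $k=f+\log t$, we obtain
\[
S(g,m)=\big(\scal_\Sigma+2\Delta_\Sigma k-|\nabla_\Sigma k|^2\big)-|\nabla_\Sigma\log t|^2-|\II|^2-Q(\nu).
\]
Passing to $g'$ leaves the bracket unchanged and divides $t$, $\nu$ and $\II$ by $W$. For any function $c$,
\[
Q(c\nu)=c^2Q(\nu)+2\nu(c^2)\dv_m\nu+\nu(\nu(c^2))-\dot c^2 .
\]
Since $W^{-2}+\omega^2=1$, this gives $Q(\nu)-Q(\nu/W)=Q(Y)+W^2\dot\omega^2$. With $\gamma=tW'/W$ we arrive at
\begin{equation}\label{eq:stretch}
S(g',m)-S(g,m)=Q(Y)+W^2\dot\omega^2+\omega^2|\II|^2+\gamma(2-\gamma)|\nabla_\Sigma\log t|^2 .
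\end{equation}
The last three terms are non-negative. Hence $S(g',m)\ge S(g,m)+Q(Y)$ on $\{t>0\}$. This holds trivially in the interior of $\{t=0\}$, and so everywhere by continuity. In case (1) we conclude that $\cL_{g'}\ge S(g,m)+\Gamma$.

In case (2), let $\phi$ be a test function and $z=2\dot\phi$. Then $4|\nabla\phi|^2_{g'}\ge z^2/W^2$, and
\[
\int Q(Y)\phi^2\,dm=\int\Big(\big(\dv_m(\Theta\nu)-D^2\big)\phi^2-(2\omega D-\Theta)\phi z\Big)dm .
\]
Insert this and \eqref{eq:stretch} into \eqref{eq:ground} for $g'$ and minimize pointwise over $z$. The result is again $\cL_{g'}\ge S(g,m)+\Gamma$.

Finally, $|dF|^2_{g'}=|dF|^2_g-|dF(Y)|^2$. By \eqref{eq:canonical}, the function $w=\exp(-f-\sigma\Gamma-\kappa|dF(Y)|^2)$ is admissible.
\end{proof}

The functions along which we stretch solve equations of capillary type.

\begin{lemma}\label{lem:exist}
Let $\xi(t)$ be bounded, with $\xi'>0$ and $\xi(t)/t$ a smooth function of $t^2$. Let $c\in\{0,1\}$ and let $H\colon\R\to\R$ be smooth with $H(0)=0$ and $H'>0$. For each smooth $u^0$ there is a smooth $u$ with values in $[\min u^0,\max u^0]$ such that
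\begin{equation}\label{eq:pde}
\dv_mX=c|X|^2+H(u-u^0),\qquad X:=\xi(|\nabla u|)\,\nu .
\end{equation}
If $c=0$, we may instead take for $H$ an increasing diffeomorphism $(-r,r)\to\R$ with $H(0)=0$. Then $|u-u^0|<r$.
\end{lemma}
\begin{proof}
We use the continuity method with data $su^0$, $s\in[0,1]$, starting from $u=0$. The linearization is invertible because $H'>0$. The maximum principle gives the stated bounds for $u$. For the second kind of $H$, evaluation at the extrema of $u-su^0$ bounds $H(u-su^0)$. In both cases $H'(u-su^0)$ therefore has a positive lower bound.

Differentiate the equation along $\nabla u$ at a maximum of $t$. There $\nabla^2u(\nabla u,\cdot)=0$ and $\nabla^2(t^2)\le0$, so the Ricci identity gives
\[
H'\cdot(t^2-s\nabla u\cdot\nabla u^0)\le-\frac{\xi(t)}t(\Ric+\nabla^2f)(\nabla u,\nabla u)\le Ct .
\]
This bounds $t$. The equation is then uniformly elliptic, and the higher estimates are standard \cite[Chapters 6 and 13]{GT}.
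\end{proof}

\section{Multi-partitioned manifolds and their weighted volume}\label{sec:part}

A map $u\colon N\to\R^n$ partitions $N$ by the $n$ hypersurfaces $\{u_j=0\}$. Its degree is the multi-partitioned index of \cite{SZ} in the case where the intersection has dimension zero. We show that the degree bounds a weighted volume from below. For $f=0$ the estimate follows from Hadamard's inequality. Its point is that regions where $f$ is very large hardly contribute, whatever their volume.

\begin{theorem}\label{theo:part}
Let $n\le7$ and $A,r>0$. There is $K=K(n,A,r)$ with the following property. Let $(N,g)$ be a closed oriented $n$-manifold and $m=e^{-f}\vol_g$ with $\sigma S(g,m)\ge f$. Let $u\colon N\to\R^n$ be smooth with $|\nabla u_j|<A$ for all $j$. Let $\ell>0$, let $\Omega\subset N$ be open with $|u|_\infty>\ell+2r$ on $\partial\Omega$, and let $d$ be the degree of $u|_\Omega$ over $0$. Then for all $\theta\in(0,1]$,
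\[
|d|\,(2\ell)^n\le e^{K\theta}\int_{\Omega\cap\{|u|_\infty\le\ell+r\}}\exp\Big(\sum_j(|\nabla u_j|-1)\Big)\min\big(e^{(1-\theta)f},e^{K/\theta}\big)\,dm .
\]
\end{theorem}
\begin{proof}
Put $K_0=\pi A/r$ and $h(z)=K_0\tan(\pi z/2r)$, so that $2Ah'-h^2=K_0^2$. Put $c=1+\sigma K_0^2$, $K=n(A+c)$ and
\[
\Psi_k(\tau)=\min(\tau,\;K-kA+\theta\tau)-kc\theta .
\]
Choose smooth functions $e_j$ with $|\nabla u_j|\le e_j\le A$, and a smooth function $\alpha>0$ which is $\ge1$ on the domain of integration. Put $b_k=\alpha\exp\sum_{j>k}(e_j-1)$.

We construct closed submanifolds $N=\Sigma_0\supset\dots\supset\Sigma_n$, possibly empty, with $\dim\Sigma_k=n-k$. They carry continuous functions $\tau_k$ such that
\begin{equation}\label{eq:induct}
\theta\sigma\cL_{\Sigma_k}\ge\Psi_k(\tau_k),\qquad \int_{\Sigma_k}b_ke^{-\tau_k}\le(2\ell)^{-k}\int_Nb_0e^{-\tau_0}.
\end{equation}
We start with $\tau_0=\max(\theta f,f-K/\theta)$, for which $\Psi_0(\tau_0)\le\theta f$.

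Suppose that $\Sigma_k$ and $\tau_k$ are given. We first choose a new weight. Let $\tilde\Psi$ be smooth with
\[
0\le\min(\tau,\;K-(k+1)A+\theta\tau)-kc\theta-\tilde\Psi(\tau)\le\theta .
\]
There is a smooth function $\tau$ on $\Sigma_k$ such that, for $\rho=b_{k+1}e^{-\tau}$, the weighted scalar curvature $S_\rho$ of $(\Sigma_k,\rho\vol)$ satisfies $\theta\sigma S_\rho=\tilde\Psi(\tau)$. Indeed, this is a semilinear equation for $\sqrt\rho$, and small and large multiples of $\sqrt{b_{k+1}}$ are sub- and supersolutions. Testing \eqref{eq:induct} with $\sqrt\rho$ gives
\[
\int_{\Sigma_k}\rho\,\big(\tilde\Psi(\tau)-\Psi_k(\tau_k)\big)\ge0 .
\]
On the other hand, with $\Lambda=\tau-\tau_k$ we have pointwise
\[
e_{k+1}+\tilde\Psi(\tau)-\Psi_k(\tau_k)\le\max(\Lambda+e_{k+1},\,\theta\Lambda)\le\exp(\Lambda+e_{k+1}-1).
\]
For the first inequality, distinguish which entry realizes the minimum in $\Psi_k(\tau_k)$. Multiplying by $\rho$ and integrating, we find
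\[
\int_{\Sigma_k}\rho\,e_{k+1}\le\int_{\Sigma_k}b_ke^{-\tau_k}.
\]
By the coarea formula and Sard's theorem there is $s=s_{k+1}\in(-\ell,\ell)$ such that $s$ and $s\pm r$ are regular values of $u_{k+1}|_{\Sigma_k}$ and
\begin{equation}\label{eq:level}
\int_{\Sigma_k\cap\{u_{k+1}=s\}}\rho\le\frac1{2\ell}\int_{\Sigma_k}b_ke^{-\tau_k}.
\end{equation}

We now replace this level set by a stable hypersurface. Put $E_0=\Sigma_k\cap\{u_{k+1}<s\}$, write $h$ for $h(u_{k+1}-s)$, and minimize
\[
\int_{\partial^*E}\rho+\int_{\Sigma_k}(1_E-1_{E_0})\,h\rho
\]
over sets $E\subset\Sigma_k$ of finite perimeter which agree with $E_0$ outside a compact subset of $\{|u_{k+1}-s|<r\}$. Because $h$ blows up at the boundary of this band and $\dim\Sigma_k\le7$, a minimizer exists and has smooth boundary $\Sigma_{k+1}$; this is the existence theorem for $\mu$-bubbles \cite{Zhu,CL}. The second integral is non-negative, so $\int_{\Sigma_{k+1}}\rho$ is at most the left side of \eqref{eq:level}.

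Let $\nu$ be the outer normal, $\II$ the second fundamental form and $\Ric_\rho=\Ric-\nabla^2\log\rho$. The weighted mean curvature of $\Sigma_{k+1}$ is $-h$. By the Gauss equation, the weighted scalar curvature of $(\Sigma_{k+1},\rho\vol)$ is
\[
S_\rho-2\Ric_\rho(\nu,\nu)+h^2-|\II|^2 .
\]
The second variation gives, for all $\phi$,
\[
\int_{\Sigma_{k+1}}|\nabla\phi|^2\rho\ge\int_{\Sigma_{k+1}}\big(\Ric_\rho(\nu,\nu)+|\II|^2-\nu(h)\big)\phi^2\rho .
\]
With \eqref{eq:ground} we obtain $\cL_{\Sigma_{k+1}}\ge S_\rho+h^2-2|\nabla h|\ge S_\rho-K_0^2$. This also holds when $\Sigma_{k+1}$ has dimension zero, with $\cL=0$. Hence \eqref{eq:induct} holds for $k+1$ with $\tau_{k+1}=\tau|_{\Sigma_{k+1}}$.

At each point of $\Sigma_n$ we have $\Psi_n(\tau_n)\le0$, and so $\tau_n\le K\theta$. It remains to count these points. For each $k$ choose a smooth function $\tilde u_k$ on $N$, within $2r$ of $u_k-s_k$, whose restriction to $\Sigma_{k-1}$ has $\Sigma_k$ as a regular zero set. The zeros of $\tilde u$ are the points of $\Sigma_n$, and they are non-degenerate. The linear homotopy from $u$ to $\tilde u$ has no zeros on $\partial\Omega$. Therefore $\Sigma_n\cap\Omega$ has at least $|d|$ points. They satisfy $|u|_\infty\le\ell+r$, so $\alpha\ge1$ there. Now \eqref{eq:induct} gives
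\[
|d|\,e^{-K\theta}\le(2\ell)^{-n}\int_Nb_0e^{-\tau_0}\,d\vol_g .
\]
Let $e_j$ tend to $|\nabla u_j|$ and let $\alpha$ decrease to the characteristic function of the compact set $\Omega\cap\{|u|_\infty\le\ell+r\}$.
\end{proof}

\begin{corollary}\label{cor:pos}
For $A<\infty$ there is $c_A>0$ such that $Z(g,F)\ge c_A|\deg F|$ whenever $F$ is homotopic to a smooth $A$-Lipschitz map $G$. In particular $V_A>0$.
\end{corollary}
\begin{proof}
Compose $G$ with a fixed smooth map $M\to\R^n$ which is a centered chart near a closed ball, and let $\Omega$ be the preimage of the open ball. Apply Theorem \ref{theo:part} to the canonical measure with $\theta=1$.
\end{proof}

\section{Minimizing sequences and their Lipschitz maps}\label{sec:min}

\begin{definition}
Let $A\in[1,\infty]$ with $V_A>0$. A sequence of triples $(N_i,g_i,F_i)$ is \emph{minimizing} for $V_A$ if the $F_i$ are $A$-Lipschitz and $Z(g_i,F_i)/|\deg F_i|\to V_A$. Subsets $E_i\subset N_i$ are \emph{negligible} if $\mu_i(E_i)\to0$. A \emph{refinement} is a minimizing sequence $(N_i,g_i',F_i)$ with $g_i'\ge g_i$ and $\mu_i'-\mu_i\to0$ in total variation.
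\end{definition}

Refinement preserves Lipschitz bounds and negligible sets. It changes the $\mu_i$-integrals of uniformly bounded functions by $o(1)$. Passing to finite coverings of the $N_i$ also preserves minimality, because $Z$ and the degree are both multiplicative. We often omit the index $i$. Constants never depend on it.

\begin{lemma}\label{lem:gain}
Given a minimizing sequence for $V_A$, let $g_i'$ be metrics for which $F_i$ is still $A$-Lipschitz. Suppose that there are admissible functions for $(N_i,g_i',F_i)$ with $w_i\vol_{g_i'}=J_im_i$ and $\int(J_i-1)_+\,d\mu_i\to0$. Then the new sequence is minimizing, $\int|J_i-1|\,d\mu_i\to0$, and $\mu_i'-\mu_i\to0$ in total variation.
\end{lemma}
\begin{proof}
We have $1-o(1)\le Z(g',F)/Z(g,F)\le\int J\,d\mu\le1+o(1)$. This gives the first two claims. The third follows from \eqref{eq:hellinger} for $g'$.
\end{proof}

The next lemma is our replacement for the Bochner formula. The term $-(n-1)|X|^2$ in it takes the place of a lower Ricci bound.

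\begin{lemma}\label{lem:bochner}
Consider a minimizing sequence and smooth functions $u_i^0$ which are uniformly bounded and uniformly Lipschitz. Fix $c$ and $H\colon\R\to\R$ as in Lemma \ref{lem:exist}, and numbers $\delta\in(0,1]$ and $0<\xi_0<t_0$. Let $L\ge10t_0$ be so large that
\[
\xi(t):=t\,(1+t^2/L^2)^{-1/2}
\]
satisfies $\xi(t_0)>\xi_0$. Let $u_i$ solve \eqref{eq:pde} for the canonical measure, and put $h=\dv_mX$ and
\[
\Xi=\frac{1-\delta}{n-1}(h+X\cdot\nabla f)^2+H'(u-u^0)\,X\cdot(\nabla u-\nabla u^0)+\frac\kappa\sigma|dF(X)|^2-(n-1)|X|^2 .
\]
Assume that $\{|X|>\xi_0,\ \Xi<3\delta\}$ is negligible. Then $\{|\nabla u|>t_0\}$ is negligible, and after a refinement $|\nabla u|\le L$ everywhere.
\end{lemma}
\begin{proof}
The functions $u$, $h$ and $\xi=|X|$ are uniformly bounded. Hence $H'(u-u^0)$ lies between two positive constants and $\Xi$ is uniformly bounded below. The equation gives
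\begin{equation}\label{eq:hdot}
\xi\tr\II=h+X\cdot\nabla f-\dot\xi,\qquad \xi\dot h=2c\,\xi^2\dot\xi+H'\,X\cdot(\nabla u-\nabla u^0).
\end{equation}
We use two stretchings with $Y=\psi X$, where $\psi$ is a non-decreasing function of $\xi$. For these, $\omega=\psi\xi$ and $D=\psi'\xi\dot\xi+\psi h$, so that
\begin{equation}\label{eq:cancel}
\dot\omega^2-D^2=2\psi\psi'\xi(\dot\xi^2-h\dot\xi)+\psi^2(\dot\xi^2-h^2).
\end{equation}

For the first stretching, let $\psi=s\exp(\Lambda\xi-1/(\xi-\xi_0))$ for $\xi>\xi_0$ and $\psi=0$ otherwise. Here $2\Lambda\xi_0=(1+L^4)/\delta$, and $s>0$ is a small constant. Then $\psi'\ge\Lambda\psi$, and $\omega$ is a profile because $t\xi'(t)\le L$. Apply Lemma \ref{lem:stretch}(2) with $\Theta=\psi^2h\xi$. By \eqref{eq:cancel},
\[
\dot\omega^2-D^2+\dv_m(\psi^2hX)=2\psi\psi'\xi\dot\xi^2+\psi^2\dot\xi^2+\psi^2\xi\dot h .
\]
Moreover $2\omega D-\Theta=\psi\xi(2\psi'\xi\dot\xi+\psi h)$. Therefore
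\[
\Gamma\ge\psi^2\Big(\xi^2|\II|^2+(1+2\Lambda\xi_0)\dot\xi^2+\xi\dot h-Cs^2(1+\dot\xi^2)\Big).
\]
Now use \eqref{eq:hdot}, together with
\[
\xi^2|\II|^2\ge\frac{(\xi\tr\II)^2}{n-1}\ge\frac{1-\delta}{n-1}(h+X\cdot\nabla f)^2-\frac{\dot\xi^2}\delta,\qquad 2c\,\xi^2\dot\xi\ge-\delta-\frac{L^4\dot\xi^2}\delta .
\]
For small $s$ the total coefficient of $\dot\xi^2$ is non-negative. Also $\log W\le\omega^2/2+\omega^4$, and $1/2=\sigma(n-1)$. We can thus fix $s$, independently of $i$, such that
\[
J\le\exp\big(-\sigma\psi^2(\Xi-2\delta)\big).
\]
So $J$ is uniformly bounded, and $J\le e^{-\sigma\delta\psi^2}$ outside a negligible set. Lemma \ref{lem:gain} gives $\int|J-1|\,d\mu\to0$. On $\{t>t_0\}$ we have $\psi\ge\psi(\xi(t_0))>0$. Hence this set is negligible.

For the second stretching we return to the original metrics. Let $\psi=\eta(t)/L$, where $\eta=0$ on $[0,t_0]$, $\eta=1$ on $[L,\infty)$ and $0\le t\eta'\le1/2$. We have $t\xi\xi'=\xi^2(1-\xi^2/L^2)$, and $\xi^2\le L^2/2$ for $t\le L$. It follows that $tW'/W\le2$, so $\omega$ is a profile. Also $t/W\le L$.

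Take $\Theta=2\chi(t)\omega D$, where $\chi$ increases from $0$ on $[0,L]$ to $1$ on $[2L,\infty)$. We estimate $\Gamma$ in three ranges.
\begin{itemize}
\item For $t\le L$ we have $\Gamma\ge W^2(\dot\omega^2-D^2)\ge-C$ by \eqref{eq:cancel}.
\item For $L\le t\le2L$, the function $D=h/L$ is bounded, and $\Gamma\ge\dot\xi^2/L^2-C(1+|\dot\xi|)$ is bounded below.
\item For $t\ge2L$ we have $\Gamma\ge(\dot\xi^2+2\xi\dot h)/L^2\ge t/C-C$ by \eqref{eq:hdot}.
\end{itemize}
Since $W\le1+t/L$, the function $J$ is uniformly bounded. It equals $1$ outside the negligible set $\{t>t_0\}$. By Lemma \ref{lem:gain} the stretched metrics form a refinement.
\end{proof}

We also need to turn a Lipschitz bound which holds outside a negligible set into one which holds everywhere.

\begin{lemma}\label{lem:trunc}
Consider a minimizing sequence, numbers $L,r>0$ and smooth, uniformly Lipschitz functions $u_i^0$ such that $\{|\nabla u^0|>L\}$ is negligible. After a refinement there are smooth functions $u_i$ with $|u_i-u_i^0|<r$ and $|\nabla u_i|\le2L$.
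\end{lemma}
\begin{proof}
Choose small numbers $\eps=\eps_i\to0$. Take a profile with $\omega=\eps t$ on $[0,L]$, with $0<tW'/W\le1$ for $t>0$, and with $tW'/W=1$ for $t\ge L+\eps$. Then $t/W\le2L$.

Let $|\nabla u^0|\le C_0$, and put $K_0=\pi C_0/r$ and $H(z)=K_0\tan(\pi z/2r)$. Solve $\dv_mY=H(u-u^0)$ by Lemma \ref{lem:exist}. In Lemma \ref{lem:stretch}(1) we have $\Gamma\ge H^2-2C_0\omega H'\ge-K_0^2\omega$. Thus $J\le We^{\sigma K_0^2\omega}$.

Testing the equation with $u-u^0$ gives $\int\omega\,(t-|\nabla u^0|)\,d\mu\le0$, and therefore
\[
\int\omega\,(t-L)_+\,d\mu\le\eps L^2+C_0\,\mu(|\nabla u^0|>L)\longrightarrow0 .
\]
Fix a small $\delta>0$. For $t\le L+\delta$ we have $J\le1+C\sqrt\delta+o(1)$. For $t\ge L+\delta$ and $\eps<\delta/2$, the function $\omega$ is bounded below in terms of $\delta$, so $J\le C_\delta\,\omega\,(t-L)$. Hence $\int(J-1)_+\,d\mu\to0$, and Lemma \ref{lem:gain} applies.
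\end{proof}

We now fix notation for coverings of $M$. By residual finiteness, $M$ has connected finite coverings $\hat M$ of arbitrarily large injectivity radius. The letter $a$ runs through the preimages in $\hat M$ of a base point of $M$. Choose smooth functions $d_a\ge0$ on $\hat M$ with $|d_a-\dist(\cdot,a)|\le1$ and $|\nabla d_a|\le2$. Since $\pi_1M$ grows at most exponentially, there is $\beta>2$ such that
\begin{equation}\label{eq:growth}
\sum_ae^{-(\beta-2)d_a}\le C,
\end{equation}
with $\beta$ and $C$ independent of $\hat M$. Put $R_0=2\operatorname{diam}M+2$. At each point of $\hat M$ there is an index $a_0$ with $d_{a_0}\le R_0/2$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.

For $R\ge R_0$ we always use a covering of injectivity radius at least $10R$. Within this distance of $a$, the curvature bound gives
\begin{equation}\label{eq:hess}
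\nabla^2\cosh\dist(\cdot,a)\ge\cosh\dist(\cdot,a).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:lip}]
Fix $A<\infty$ and a minimizing sequence for $V_A$, which is positive by Corollary \ref{cor:pos}. We will produce another minimizing sequence for $V_A$ whose maps are homotopic to $A_1$-Lipschitz maps, with $A_1$ independent of $A$. This suffices. Indeed, Corollary \ref{cor:pos} then gives $V_A\ge c_{A_1}$ for all $A$. Since $V_A$ decreases to $V_\infty$, a diagonal sequence is as required.

Let $B$ be large, and let $R$ be large depending on $B$. In this proof, $C$ may depend on $A$ but not on $B$, $R$ or $\hat M$. After passing to coverings of the $N_i$, the maps $F_i$ lift to $\hat M$. We write $d_a$ also for $d_a\circ F$.

For each $a$ in turn, apply Lemma \ref{lem:bochner} with $u^0=\beta d_a$, $c=0$, $H(z)=nz$ and $\delta=1$. As $X\cdot\nabla u\ge|X|^2$ and $|X\cdot\nabla u^0|\le2\beta|dF(X)|$, we have
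\[
\Xi\ge|X|^2-2n\beta|dF(X)|+\frac\kappa\sigma|dF(X)|^2\ge|X|^2-\frac{n^2\beta^2\sigma}\kappa .
\]
The hypothesis of the lemma thus holds with $\xi_0$, $t_0$ and $L$ depending only on $M$ and $\kappa$. This is the only place where $\kappa>0$ is needed. After finitely many refinements we have $L$-Lipschitz functions $u_a$.

Put $z_a=\beta d_a-u_a$, so that the equation for $u_a$ is $\dv_mX=-nz_a$. We test it, in the metric in which it was solved, with $\phi_\pm=\exp(\pm2z_a-(\beta-1)d_a)$. Because $\pm X\cdot\nabla\log\phi_\pm\le C|X|-2|X|^2$ is bounded above, we get $\int\pm z_a\phi_\pm\,d\mu\le C\int\phi_\pm\,d\mu$. Jensen's inequality for the measure $\phi_\pm\mu$ then gives $\int\phi_\pm\,d\mu\le C\int e^{-(\beta-1)d_a}\,d\mu$. These bounds persist up to $o(1)$ under the later refinements. By \eqref{eq:growth},
\begin{equation}\label{eq:moment}
\limsup_i\int T\,d\mu\le C,\qquad T:=\sum_ae^{2|z_a|-(\beta-1)d_a}.
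\end{equation}

Let $\tau$ be smooth with $\tau(z)=z$ for $|z|\le B$, $0\le\tau'\le1$ and $|\tau|\le B+1$. Put
\[
p_a=\chi(d_a/R)\exp\big(-\beta d_a+\tau(z_a)\big).
\]
Let $F'(x)$ be the minimum point of $\sum_ap_a(x)\cosh\dist(\cdot,a)$ on the ball of radius $2R$ around $F(x)$. By \eqref{eq:hess}, $F'$ is smooth and homotopic to $F$. With $r_a=\dist(F',a)$, implicit differentiation bounds its operator norm:
\[
\|dF'\|\le\frac{\sum_a|\nabla p_a|\cosh r_a}{\sum_ap_a\cosh r_a}.
\]
The weights satisfy
\[
|\nabla p_a|\le Lp_a+C\,1_{\{|z_a|>B\}}\,p_a+C\,1_{\{d_a\ge R/2\}}\,e^{B-\beta d_a}.
\]
Furthermore $\cosh r_a\le Ce^{d_a}\cosh r_{a_0}$ and $1/p_{a_0}\le C\min(e^B,T^{1/2})$. Hence the third term contributes at most $Ce^{2B-R/2}$ to $\|dF'\|$, and we choose $R$ to make this at most $1$. The second term contributes at most $C$, and also at most $Ce^{-B}T^{3/2}$. By \eqref{eq:moment},
\[
\|dF'\|\le C,\qquad\limsup_i\mu\big(\|dF'\|>L+2\big)\le Ce^{-2B/3}.
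\]

Project to $M$, let $B\to\infty$ and take a diagonal sequence. It is minimizing for $V_A$, the maps $F'\colon N\to M$ are uniformly Lipschitz, and $\{\|dF'\|>L+2\}$ is negligible. Fix an embedding of $M$ in a Euclidean space with $1$-Lipschitz coordinates. Apply Lemma \ref{lem:trunc} to each coordinate of $F'$ in turn, with $r$ so small that the resulting map lands in a fixed tubular neighborhood. Its projection to $M$ is homotopic to $F$, and its Lipschitz constant is bounded in terms of $M$ and $L$ only.
\end{proof}

Now that $V_\infty>0$ is known, we may also use variations which shrink the metric.

\begin{lemma}\label{lem:constant}
For every minimizing sequence for $V_\infty$ and every $\delta>0$, the set $\{|f+n/2|+|\nabla f|>\delta\}$ is negligible.
\end{lemma}
\begin{proof}
For $g'=e^{2\psi}g$ and $m'=e^{-f-(n-1)\psi}\vol_{g'}$, the conformal change formulas give
\[
S(g',m')=e^{-2\psi}\big(S(g,m)-2\nabla\psi\cdot\nabla f-(n-1)|\nabla\psi|^2\big).
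\]
The function $w=\exp(\kappa|dF|^2_{g'}-\sigma S(g',m'))$ is admissible. Put $j=f+n/2$. By \eqref{eq:canonical}, $w\vol_{g'}=Jm$ with
\[
\log J=(1-e^{-2\psi})j+\frac n2\big(e^{-2\psi}-1+2\psi\big)+\sigma e^{-2\psi}\big(2\nabla\psi\cdot\nabla f+(n-1)|\nabla\psi|^2\big).
\]
Take $\psi=-s\arctan j$ with a small constant $s>0$. Then
\[
\log J\le-c\Big(j\arctan j+\frac{|\nabla f|^2}{1+j^2}\Big)
\]
for some $c>0$, and the claim follows from Lemma \ref{lem:gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We may assume that $F$ is smooth and of non-zero degree. The function $\exp(\kappa|dF|^2-\sigma\scal_g)$ is admissible, and $\sigma n(n-1)=n/2$. Letting $\kappa\to0$, we see that it suffices to prove
\begin{equation}\label{eq:goal}
V_\infty\ge e^{n/2}\vol(M)\qquad\text{for every }\kappa>0 .
\end{equation}
Take the sequence and the $A_1$-Lipschitz maps $G_i$ of Proposition \ref{prop:lip}, and fix a small $\eps>0$. For $R$ to be chosen, pass to coverings such that $G_i$ lifts to $\hat M$, and write $d_a$ for $d_a\circ G$. In the first two steps, $C$ may depend on $\eps$ but not on $R$ or $\hat M$. Constants in $O(\eps)$ depend only on $n$.

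\smallskip
\emph{Step 1: the sharp gradient estimate.} Put $\xi_0=(n-1)(1+\eps/2)$ and $t_0=(n-1)(1+\eps)$, and fix $L$ as in Lemma \ref{lem:bochner}. We apply that lemma for each $a$ in turn, with
\[
u^0=\beta d_a,\qquad c=1,\qquad H(z)=2\delta\log\frac{1+e^z}2 .
\]
Note that $0<H'<2\delta$ and $2\delta(z_+-1)\le H(z)\le\delta(e^z-1)$. By Lemma \ref{lem:constant}, at each stage $|\nabla f|\le\delta$ outside a negligible set. Where this holds and $\xi=|X|>\xi_0$, we have for small $\delta$
\[
\Xi\ge\frac{1-\delta}{n-1}\big(\xi^2-2\delta-\delta\xi\big)^2-4\delta\beta A_1\xi-(n-1)\xi^2 .
\]
Because $\xi_0>n-1$, we can fix $\delta$, independently of $\hat M$, such that this is at least $3\delta$. After finitely many refinements we have $L$-Lipschitz functions $u_a\ge0$, bounded uniformly in $i$, such that $\max_a|\nabla u_a|\le t_0$ outside a negligible set.

Testing the equation with $e^{-u}$ gives $\int He^{-u}\,d\mu=\int(X\cdot\nabla u-|X|^2)e^{-u}\,d\mu\ge0$. Hence $\int e^{-u}\,d\mu\le\int e^{-u^0}\,d\mu$. Testing it with $e^{-u^0}$ gives
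\[
\int He^{-u^0}d\mu=\int(X\cdot\nabla u^0-|X|^2)e^{-u^0}d\mu\le C\int e^{-u^0}d\mu .
\]
Hence $\int(u-u^0)_+e^{-u^0}\,d\mu\le C\int e^{-u^0}\,d\mu$. Summing over $a$ and using \eqref{eq:growth}, we obtain
\begin{equation}\label{eq:tight}
\limsup_i\int(T+u_{a_0})\,d\mu\le C,\qquad T:=\sum_ae^{-u_a}.
\end{equation}

\smallskip
\emph{Step 2: a partition of unity.} Put
\[
q_a=\chi(d_a/R)^2e^{-u_a}+\frac TR\,\chi(d_a/R_0)^2,\qquad q=\sum_aq_a,\qquad p_a=q_a/q .
\]
Then $q\ge e^{-u_{a_0}}+T/R$. The expression $|\nabla v|^2/v$ is subadditive in $v\ge0$, where we read it as $0$ at zeros of $v$. Therefore
\[
I:=\sum_a\frac{|\nabla p_a|^2}{p_a}\le\frac1q\sum_a\frac{|\nabla q_a|^2}{q_a}\le(1+\eps)\max_a|\nabla u_a|^2+C\min\Big(1,\frac{Te^{u_{a_0}}}R\Big).
\]
In particular $I\le C$ everywhere. By \eqref{eq:tight} and Markov's inequality, we can now fix $R$, and with it $\hat M$, such that
\begin{equation}\label{eq:E}
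\limsup_i\int E\,d\mu\le1+O(\eps),\qquad E:=\exp\Big(\frac{n\sqrt I}{n-1}-n\Big).
\end{equation}

\smallskip
\emph{Step 3: partitions from the barycenter.} Let $b_a=\log\cosh\dist(\cdot,a)$. Then $|db_a|<1$, and $\nabla^2b_a\ge1-db_a\otimes db_a$ by \eqref{eq:hess}. Let $\Phi(x)$ be the minimum point of $\sum_ap_a(x)b_a$ on the ball of radius $2R$ around $G(x)$. The map $\Phi\colon N\to\hat M$ is homotopic to $G$.

For $y$ near $\Phi(x)$, the endomorphism $P_0=\sum_ap_a(x)\,db_a\otimes db_a$ of $T_y\hat M$ has trace less than $1$. So $P=P_0+(1-\tr P_0)/n$ is positive definite with trace $1$. Put
\[
U(x,y)=\frac{\sqrt n}{n-1}\,P^{-1/2}\sum_ap_a(x)\nabla b_a(y)\in T_y\hat M .
\]
This vanishes exactly for $y=\Phi(x)$. We claim that there
\begin{equation}\label{eq:U}
|d_xU|^2\le\frac{nI}{(n-1)^2},\qquad\det d_yU\ge1 .
\end{equation}
Indeed, for $v\in T_xN$ and a unit vector $e\in T_y\hat M$, the Cauchy--Schwarz inequality and $P_0\le P$ give
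\[
\Big(\sum_adp_a(v)\,db_a(P^{-1/2}e)\Big)^2\le\sum_a\frac{dp_a(v)^2}{p_a}.
\]
This proves the first claim. For the second, use $\sum_ap_a\nabla^2b_a\ge1-P$ and the following inequality from \cite[Appendix B]{BCG95}: if $n\ge3$ and $P$ is a positive definite symmetric $n\times n$ matrix of trace $1$, then
\[
\frac{(\det P)^{1/2}}{\det(1-P)}\le\Big(\frac{\sqrt n}{n-1}\Big)^n .
\]

Both $\Phi$ and $U$ depend on $x$ only through $(G(x),(u_a(x))_a)$. This is a uniformly Lipschitz map into a fixed compact set, and the dependence is given by smooth functions which are independent of $i$. All the following estimates are therefore uniform in $x$ and $i$.

Fix a small $\rho>0$ such that $y\mapsto U(x,y)$, read in a radially parallel frame, is a uniformly bi-Lipschitz embedding of the ball of radius $2\rho$ around $\Phi(x)$. For $y\in\hat M$ put $\Omega_y=\Phi^{-1}(B_\rho(y))$. An orthonormal frame at $y$ turns $U(\cdot,y)$ into a map $u\colon\Omega_y\to\R^n$. A cutoff extends it to a uniformly Lipschitz map on $N$.

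By strict convexity, $\sum_ap_a(x)\nabla b_a(y)$ has negative inner product with $\exp_y^{-1}\Phi(x)$ whenever $\Phi(x)\ne y$. Deforming $P$ to the identity, we see that the degree of $u|_{\Omega_y}$ is $\pm\deg\Phi$.

Let $\ell$ be small and $r=\eps\ell$. Then $|u|_\infty>\ell+2r$ on $\partial\Omega_y$. On $\Omega_y\cap\{|u|_\infty\le\ell+r\}$ we have $\dist(\Phi,y)=O(\ell)$. By \eqref{eq:U}, for small $\ell$ we have there
\[
\exp\sum_j(|\nabla u_j|-1)\le(1+\eps)E .
\]

\smallskip
\emph{Step 4: averaging.} Apply Theorem \ref{theo:part} to each of these maps $u$ and to the canonical measure. Average over the frames at $y$, and integrate over $y\in\hat M$.

The average over frames of the characteristic function of the cube $\{|u|_\infty\le\ell+r\}$ is a radial function of $U$. Its integral over $\R^n$ is $(2\ell+2r)^n$. By the determinant bound in \eqref{eq:U}, for fixed $x$ its integral over $y\in B_\rho(\Phi(x))$ is at most $(1+\eps)(2\ell+2r)^n$ if $\ell$ is small. Since $|\deg\Phi|\vol(\hat M)=|\deg F|\vol(M)$, we arrive at
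\[
|\deg F|\vol(M)\le(1+O(\eps))\,e^{K\theta}\,Z(g,F)\int E\,\min\big(e^{(1-\theta)f},e^{K/\theta}\big)\,d\mu ,
\]
with $K$ independent of $i$ and $\theta$. For fixed $\theta$ the integrand is uniformly bounded. Let $i\to\infty$. Lemma \ref{lem:constant} and \eqref{eq:E} give
\[
\vol(M)\le(1+O(\eps))\,e^{K\theta}\,e^{-(1-\theta)n/2}\,V_\infty .
\]
Letting first $\theta\to0$ and then $\eps\to0$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:yamabe}]
The group $\pi_1M$ is finitely generated and linear, hence residually finite. Passing to the orientation covering if necessary, we see that \eqref{eq:main} holds for all metrics on $M$, with $F$ the identity.

By scaling, no metric has $\scal\ge0$. So each conformal class has negative Yamabe constant and contains a unique metric $g$ with $\scal_g=-n(n-1)$. The Yamabe constant of the class is $-n(n-1)\vol(M,g)^{2/n}$. By Theorem \ref{theo:main} this is largest for the hyperbolic class.

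Now suppose that $\scal_g\ge-n(n-1)$ and that the volumes agree. Then equality holds in \eqref{eq:main}, and $\scal_g=-n(n-1)$. Thus $g$ minimizes the left side of \eqref{eq:main}. Its first variation at $g$ in the direction $k$ is $\int\langle\sigma\Ric+g/2,k\rangle\,d\vol_g$, so $\Ric=-(n-1)g$. By the rigidity theorem of \cite{BCG95}, a metric on $M$ with $\Ric\ge-(n-1)$ and the hyperbolic volume is hyperbolic.
\end{proof}

\section{Generalization to higher dimensions and open questions}\label{sec:open}

The equations in Sections \ref{sec:basics} and \ref{sec:min} have smooth solutions in every dimension. The restriction $n\le7$ enters only through the hypersurfaces $\Sigma_k$ in Section \ref{sec:part}. Consequently, Theorems \ref{theo:main} and \ref{theo:yamabe} hold in each dimension in which Theorem \ref{theo:part} holds. For this it would be enough to find smooth hypersurfaces, close to the level sets, which satisfy \eqref{eq:induct} with $c$ replaced by any constant depending only on $n$, $A$ and $r$.

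\begin{question}
\begin{enumerate}
\item Does Theorem \ref{theo:part} hold for $n\ge8$? For spin manifolds, can it be proved with the Dirac operator, as a quantitative form of the index theorem of \cite{SZ}?
\item Residual finiteness allows us to stretch along one function at a time. Can it be removed from Theorem \ref{theo:main}?
\item Let $M$ be hyperbolic, and let $g_i$ be metrics with $\scal\ge-n(n-1)$ whose volumes tend to the hyperbolic volume. Do they converge to the hyperbolic metric after the removal of sets of small volume and perimeter?
\item Does the locally symmetric metric realize the Yamabe invariant of every closed irreducible locally symmetric space of non-compact type? The gradient estimate in Step 1 is sharp only in constant curvature.
\end{enumerate}
\end{question}

\end{document}
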